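\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sse}{\subseteq}
\newcommand{\eps}{\varepsilon}

\title{Embedding Single-Source $k$-Edge-Connectivity into Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Single-source $k$-edge-connectivity is the covering integer program
\[
\min\{c^\top x \mid x(\partial S)\ge k \text{ for every } S \text{ containing a terminal but not the root},\ x\in\{0,1\}^E\}
\]
on an undirected $n$-vertex graph. For $k=1$, its online, group and buy-at-bulk variants can all be solved by first embedding the graph into a random tree. No such reduction was known for $k\ge 3$.

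\medskip
We give one for every $k$. In polynomial time, and without seeing the terminals, we sample a tree whose leaves are vertices and whose nodes carry sets of edges. The sets on the path to a leaf $k$-edge-connect that leaf to the root. For every terminal set, the subtree it spans has expected cost $O(\log^8 n\,\log^3(2k))$ times the optimum. As consequences we get (a) offline and online algorithms with polylogarithmic ratios for the group version, in which one vertex of each group must be $k$-edge-connected to the root, and (b) a routing on $k$ disjoint paths that is within a polylogarithmic factor of optimal, in expectation, for all demands and all concave cost functions. For $k\ge3$, no nontrivial approximation for the group version was known in general graphs, even offline.

\medskip
The main idea is to cluster the graph using dual potentials of minimum-cost flows in place of distances. We also show that no such embedding exists for arbitrary pairs or for mixed requirements.
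\end{abstract}

\section{Introduction}\label{sec:intro}

Survivable network design is a basic example of a covering integer program in which the upper bounds on the variables matter. Its single-source form is:
\begin{alignat}{2}
\min\quad & \textstyle\sum_{e\in E} c_e x_e \tag{IP}\label{eq:ip}\\
\text{subject to:}\quad & \textstyle\sum_{e\in\partial S} x_e\ge k &\qquad& \forall S\sse V\setminus\{r\} \text{ with } S\cap T\ne\emptyset,\notag\\
& x_e\in\{0,1\} && \forall e\in E.\notag
\end{alignat}
Here $G=(V,E)$ is an undirected multigraph on $n\ge2$ vertices with rational costs $c_e\ge0$, the vertex $r$ is the \emph{root}, $T$ is the set of \emph{terminals}, and $\partial S$ is the set of edges leaving $S$. A vertex $v$ is \emph{$k$-connected} in $H\sse E$ if $H$ contains $k$ edge-disjoint $v$--$r$ paths. Let $W$ be the set of vertices $v\neq r$ that are $k$-connected in $E$. For $T\sse W$, let $\opt(T)$ be the optimal value of~\eqref{eq:ip}.

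Gupta and Nagarajan~\cite{GN} solve any covering integer program with upper bounds online, losing the product of the logarithms of its row and column sparsities. A variable of~\eqref{eq:ip} can occur in exponentially many rows, so here their bound is only $O(n\log|E|)$. For $k=1$ there is a structural way around this. One replaces the graph by a random tree~\cite{Bartal,FRT}, on which each terminal has just one way to reach the root. This step does more than solve the online problem: it also handles groups, buy-at-bulk costs and many other variants. For larger $k$, the known methods for these problems lose a factor polynomial in $k$, give up part of the connectivity, or stop at $k=2$.

In this paper we carry out the reduction to trees for every $k$. A \emph{tree embedding} of $(G,r,k)$ is a rooted tree with leaf set $W$, in which each node $U$ carries a set $E_U\sse E$. We require that each leaf $v$ be $k$-connected in the union $P_v$ of the sets carried by $v$ and its ancestors. For $T\sse W$, let $w(T)$ be the sum of $c(E_U)$ over the nodes $U$ whose subtree contains a leaf of $T$. Then $w(T)\ge\opt(T)$. Our main result (Theorem~\ref{thm:main}) is a polynomial-time algorithm that samples a tree embedding with
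\[
\E[w(T)]\ \le\ \alpha\cdot\opt(T)\quad\text{for every } T\sse W,\qquad\text{where } \alpha=O(\log^8 n\,\log^3(2k)).
\]
The connectivity is exact, and no edge is duplicated. We have not optimized the exponents. The result has the following consequences.
\begin{itemize}
\item[(a)] \emph{Groups.} Given $m$ groups of vertices, we must make some vertex of each group $k$-connected. We obtain an $O(\alpha\log n\log(2m))$-approximation algorithm, and a polylogarithmic competitive ratio when the groups arrive online (Theorem~\ref{thm:group}). To our knowledge, no nontrivial approximation was known in general graphs for any $k\ge3$. Chalermsook et al.~\cite{CDELV} asked for which values of $k$ a polylogarithmic ratio is possible. When the groups share one requirement, the answer is all of them.
\item[(b)] \emph{Oblivious network design.} Each vertex can commit in advance to $k$ disjoint paths, so that the expected cost is $O(\alpha)$ times the optimum for every choice of demands and every concave cost function (Theorem~\ref{thm:bulk}). In particular, \eqref{eq:ip} has a universal solution, which can be bought online.
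\end{itemize}
The restriction to one root and one requirement is necessary for an embedding of this kind. Appendix~\ref{sec:limits} shows that dropping either forces a loss of $\Omega(\sqrt n)$. Our results do not settle whether online survivable network design with arbitrary pairs has a polylogarithmic ratio.

\medskip
{\bf Our Techniques.} Each node of our tree is a cluster of vertices, among which a polylogarithmic number are \emph{hubs}. A hub buys $k$ disjoint paths that end at the root or at hubs of the parent cluster. Since edge-connectivity is transitive, these paths may overlap earlier purchases without harm. One hub per cluster would not do: on a cycle with $k=2$, a vertex is cheap to connect only if it has a hub on each side. At each cost scale $D$ we therefore need two things. Every vertex should reach the hubs of its cluster at cost about $D$, and only about $\opt(T)/D$ clusters should contain terminals.

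We carve the clusters with sublevel sets of optimal dual potentials of minimum-cost flows, which we call \emph{cones}. Cones interpolate between distance functions and minimum cuts. They do not define a metric, but they satisfy two uncrossing inequalities, and these suffice to bound the number of clusters by an argument about tournaments. A halving argument then shows that logarithmically many families of cones leave each cluster in need of only a few hubs. Finally we must overlay many partitions, which could multiply their numbers of clusters. To prevent this, we bound the number of edges that each partition cuts in a $2k$-edge-connected graph on the terminals. These numbers add under overlays, and they control the number of clusters.

Several ingredients are borrowed. Carving balls with random radii or in random order comes from~\cite{LS,Bartal,CKR,FRT}. Our uncrossing lemmas adapt the arguments of Gomory and Hu~\cite{GH} to potentials, whose submodularity is standard~\cite{Murota}. Connecting terminals to one another instead of to the root is an idea of Chuzhoy and Khanna~\cite{CK}. The hubs are chosen by Clarkson's sampling method~\cite{Clarkson}.

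\medskip
{\bf Related Work.} The closest predecessor is the work of Gupta, Krishnaswamy and Ravi~\cite{GKR10}. They used low-stretch spanning trees to approximate the group and buy-at-bulk problems for $k=2$. See also Khandekar, Kortsarz and Nutov~\cite{KKN} for groups with $k=2$. For $k=1$, universal and oblivious solutions were studied in~\cite{JLNRS,GHR}.

\emph{Online algorithms.} Gupta, Krishnaswamy and Ravi~\cite{GKR12} gave an $\tilde O(k\log^3 n)$-competitive algorithm for arbitrary pairs with requirements at most $k$. Polylogarithmic ratios are known if the requirements may be relaxed by a constant factor~\cite{DEHLS}. Hajiaghayi and Seddighin~\cite{HS} recently reduced this factor to $1+\eps$, with ratio $O(\eps^{-1}\log^3 n)$ for uniform requirements, and left exact connectivity open. The lower bound for online Steiner tree~\cite{IW} shows that $\alpha=\Omega(\log n)$ is necessary.

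\emph{Offline algorithms.} Jain~\cite{Jain} gave a $2$-approximation for~\eqref{eq:ip} and its extension to arbitrary pairs. The group problem in~(a) is called \emph{restricted} in~\cite{CDELV}, where it is approximated for bounded $k$ and bounded treewidth. In the \emph{relaxed} group problem the $k$ paths may end at different vertices of the group. That problem has a $\mathrm{poly}(k,\log n,\log m)$-approximation~\cite{CLLZ} and is $k^{\Omega(1)}$-hard to approximate~\cite{CGL}. It is remarked in~\cite{CDELV}, without proof, that this hardness extends to the restricted problem. There the groups may have different requirements, and Theorem~\ref{thm:group} shows that any such hardness needs many distinct ones.

\section{An Algorithm for a Single Scale}\label{sec:single}

This section gives a random partition of $V$ for one cost scale. Throughout the paper,
\[
\ell=\lceil\log_2 n\rceil+1\qquad\text{and}\qquad \lambda=\lfloor\log_2 k\rfloor+1 .
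\]
We write $A+v$ and $A-v$ for adding and removing an element, and $\wedge,\vee$ for the pointwise minimum and maximum.

\medskip
{\bf Cones.} For a vertex $x$ and a nonempty set $A\not\ni x$, let $\kappa_j(x,A)$ be the minimum cost of $j$ edge-disjoint paths from $x$ to $A$. Here $\kappa_0=0$, and $\kappa_j=\infty$ if there are no such paths. The sequence $\kappa_j$ is convex. For a \emph{price} $p>0$, define
\[
\val_p(x,A)=\max_{j\ge0}\ \{pj-\kappa_j(x,A)\},
\]
and let $f_p(x,A)$ be the least $j$ attaining the maximum. Thus $f_p$ counts the paths whose marginal cost $\kappa_j-\kappa_{j-1}$ is below $p$. It is nondecreasing in $p$, and
\begin{equation}\label{eq:deriv}
\val_p(x,A)-\val_{p-\eps}(x,A)=\eps\, f_p(x,A)\qquad\text{for all sufficiently small }\eps>0 .
\end{equation}

For $h:V\to\mathbb{R}$, let
\[
\Phi(h)=\sum_{e=uv\in E}\max\{|h(u)-h(v)|-c_e,\ 0\}.
\]
Call $h$ \emph{feasible} for $(x,A,p)$ if it takes values in $[0,p]$, equals $0$ at $x$, and equals $p$ on $A$. By minimum-cost flow duality, $\val_p(x,A)$ is the minimum of $\Phi(h)$ over feasible $h$. Negating $h$ or adding a constant to it does not change $\Phi(h)$. Since each term of $\Phi$ is a convex function of a difference,
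\begin{equation}\label{eq:submod}
\Phi(h\wedge g)+\Phi(h\vee g)\ \le\ \Phi(h)+\Phi(g)\qquad\text{for all } h,g .
\end{equation}
Hence the optimal functions form a compact lattice, and one of them is pointwise largest. We call it the \emph{cone} $h^p_{x,A}$. It can be computed by linear programming.

Two special cases may help. If the distance from $x$ to $A$ is at least $p$, the cone is the distance from $x$, truncated at $p$. If all costs are zero, the cone is $0$ on the smallest $x$-side of a minimum cut and $p$ elsewhere.

An edge $e=uv$ is \emph{steep} for $h$ if $|h(u)-h(v)|>c_e$. It \emph{crosses level} $\theta$ if exactly one of $h(u),h(v)$ is at most $\theta$. The levels crossed by a non-steep edge $e$ have measure at most $c_e$.

\begin{lemma}\label{lem:steep}
Each level of $h=h^p_{x,A}$ is crossed by at most $f_p(x,A)$ steep edges.
\end{lemma}
\begin{proof}
Take $j=f_p(x,A)$ edge-disjoint paths of cost $\kappa_j(x,A)$, directed from $x$ to $A$. Summing over their arcs $e=(u,v)$,
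\[
\val_p(x,A)=\sum\big(h(v)-h(u)-c_e\big)\ \le\ \Phi(h)=\val_p(x,A).
\]
Equality forces every steep edge to lie on a path, and every term of the sum to be nonnegative. So $h$ is nondecreasing along each path, and each path crosses a given level at most once.
\end{proof}

The next lemma replaces the triangle inequality.

\begin{lemma}\label{lem:uncross}
Let $h=h^p_{x,A}$ and $g=h^q_{v,B}$.
\begin{itemize}
\item[(i)] If $A\sse B$ and $q\ge p-h(v)$, then $h(u)\le h(v)+g(u)$ for all $u\in V$.
\item[(ii)] In all cases, $h(u)+g(u)\ge\min\{h(v),g(x)\}$ for all $u\in V$.
\end{itemize}
\end{lemma}
\begin{proof}
In each part we give $h'$ feasible for $(x,A,p)$ and $g'$ feasible for $(v,B,q)$ such that $\Phi(h')+\Phi(g')\le\Phi(h)+\Phi(g)$. Then both are optimal, so $g'\le g$, which is the claim.

(i) Let $s=h(v)$, $h'=h\wedge(g+s)$ and $g'=(h-s)\vee g$. We have $h'(x)=0$, and $h'=p$ on $A$ because $g+s=q+s\ge p$ there. We have $g'(v)=0$, and $g'=q$ on $B$ because $h-s\le q$ everywhere. Apply~\eqref{eq:submod} to $h$ and $g+s$.

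(ii) Let $s=\min\{h(v),g(x)\}$, $h'=h\vee(s-g)$ and $g'=(s-h)\vee g$. The choice of $s$ gives $h'(x)=g'(v)=0$ and $s\le\min\{p,q\}$, so both functions are feasible. Since $g'=s-(h\wedge(s-g))$, we can apply~\eqref{eq:submod} to $h$ and $s-g$.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $h=h^p_{x,A}$.
\begin{itemize}
\item[(i)] If $0<q\le p$ and $h\ge q$ on a nonempty set $B$, then $f_q(x,B)\le f_p(x,A)$. In particular, $f_p(x,B)\le f_p(x,A)$ for every nonempty $B\sse A$.
\item[(ii)] If $q=p-h(v)>0$, then $f_q(v,A)\le f_p(x,A)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eps>0$ be small. For (i), let $g$ be optimal for $(x,B,q-\eps)$. Then $(h-\eps)\vee g$ is feasible for $(x,A,p-\eps)$, and $h\wedge(g+\eps)$ is feasible for $(x,B,q)$. By~\eqref{eq:submod} for $h$ and $g+\eps$,
\[
\val_{p-\eps}(x,A)+\val_q(x,B)\ \le\ \val_p(x,A)+\val_{q-\eps}(x,B).
\]
For (ii), let $s=h(v)$ and let $g$ be optimal for $(v,A,q-\eps)$. Then $h\wedge(g+s)$ is feasible for $(x,A,p-\eps)$, and $(h-s)\vee g$ is feasible for $(v,A,q)$. By~\eqref{eq:submod} for $h$ and $g+s$,
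\[
\val_{p-\eps}(x,A)+\val_q(v,A)\ \le\ \val_p(x,A)+\val_{q-\eps}(v,A).
\]
In both cases the claim follows from~\eqref{eq:deriv}.
\end{proof}

{\bf Algorithm I.} The input is a price $p>0$, an integer $\delta\in[1,k]$, and a set of \emph{centers} in $V-r$. Each center $x$ comes with a set $A_x\not\ni x$ such that
\[
r\in A_x\qquad\text{and}\qquad f_p(x,A_x)\le k-\delta .
\]
The sets $A_x$ need not be related to one another. Write $h_x=h^p_{x,A_x}$ and $\eta=p/(4\ell^2)$.
\begin{quote}
(a) Draw independent exponential radii $\rho_x$ with mean $\eta$. If any radius exceeds $\ell\eta$, redraw them all. The \emph{ball} of $x$ is $\{u: h_x(u)\le\rho_x\}$.

(b) Order the centers uniformly at random. Give each vertex the \emph{label} $x$ of the first center whose ball contains it, or the label $\bot$ if there is none.
\end{quote}
The root always has label $\bot$, since $h_x(r)=p$. The radii are only compared with polynomially many rational numbers, so they can be sampled to the necessary precision in expected polynomial time.

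A draw in step~(a) is rejected with probability at most $ne^{-\ell}\le 1/2$. We may therefore analyze the \emph{free} experiment, in which the first draw is always kept. Conditioning on acceptance at most doubles the expectation of any nonnegative quantity.

Fix $T\sse W$ and an optimal solution $H$ for it, of cost $K=\opt(T)$. For a center $x$ and a terminal $t$ with $h_x(t)\le\ell\eta$, define the cone
\[
g_{x,t}=h^{\,p-h_x(t)}_{t,A_x}.
\]
We first show that $H$ spends a lot near the apex of this cone.

\begin{lemma}\label{lem:pay}
The edges of $H$ that have an endpoint $u$ with $g_{x,t}(u)\le\eta$ have total cost at least $\eta\delta$.
\end{lemma}
\begin{proof}
Let $\theta\in[0,\eta)$. We have $g_{x,t}(t)=0$ and $g_{x,t}(r)\ge p-\ell\eta>\eta$, so at least $k$ edges of $H$ cross level $\theta$ of $g_{x,t}$. By Lemmas~\ref{lem:inherit}(ii) and~\ref{lem:steep}, at most $k-\delta$ of them are steep. So at least $\delta$ non-steep edges of $H$ cross level $\theta$, and each has an endpoint $u$ with $g_{x,t}(u)\le\eta$. Integrate over $\theta$, noting that a non-steep edge $e$ contributes at most $c_e$.
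\end{proof}

\begin{lemma}\label{lem:count}
Let $N$ be the number of centers that Algorithm~I uses as labels of terminals. Then $\E[N]=O(\ell K/(\eta\delta))$.
\end{lemma}
\begin{proof}
Fix a vertex $u$. For each center $x$, let
\[
T_x=\{t\in T:\ h_x(t)\le\ell\eta \text{ and } g_{x,t}(u)\le\eta\},
\]
and let $N_u$ be the number of centers $x$ that label some terminal of $T_x$. Choose one terminal for each center counted by $N$, and apply Lemma~\ref{lem:pay} to it. This gives
\[
N\eta\delta\ \le\ \sum_{e=uv\in H}c_e\,(N_u+N_v).
\]
So it suffices to prove $\E[N_u]=O(\ell)$ in the free experiment.

Let $t\in T_x$ and $t'\in T_y$. Both $g_{x,t}$ and $g_{y,t'}$ are at most $\eta$ at $u$. By Lemma~\ref{lem:uncross}(ii), either $g_{x,t}(t')\le2\eta$ or $g_{y,t'}(t)\le2\eta$. Lemma~\ref{lem:uncross}(i) then gives
\begin{equation}\label{eq:either}
h_x(t')\le h_x(t)+2\eta\qquad\text{or}\qquad h_y(t)\le h_y(t')+2\eta .
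\end{equation}

Let $S_x=\{t\in T_x: h_x(t)\le\rho_x-2\eta\}$, and call $x$ \emph{firm} if it labels a terminal of $S_x$. Condition on the order and on all radii other than $\rho_x$. If every terminal of $T_x$ lies in an earlier ball, then $x$ is neither firm nor counted by $N_u$. Otherwise let $b$ be the least value of $h_x$ on the terminals of $T_x$ that lie in no earlier ball. Then $x$ is counted by $N_u$ exactly when $\rho_x\ge b$, and it is firm exactly when $\rho_x\ge b+2\eta$. These probabilities differ by a factor $e^2$. Hence $\E[N_u]$ is $e^2$ times the expected number of firm centers.

Now condition instead on all the radii. Say that $y\ne x$ \emph{covers} $x$ if the ball of $y$ contains $S_x$. Of any two centers, at least one covers the other. Otherwise there would be $t\in S_x$ outside the ball of $y$ and $t'\in S_y$ outside the ball of $x$, contradicting~\eqref{eq:either}. Let $\deg(x)$ be the number of centers that cover $x$. A firm center precedes all of these, so $x$ is firm with probability at most $1/(1+\deg(x))$. Among any $i$ centers, one has degree at least $(i-1)/2$. So the $i$-th smallest degree is at least $(i-1)/2$, and the expected number of firm centers is at most $\sum_{i=1}^n 2/(i+1)=O(\ell)$.
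\end{proof}

A bound on the number of labels is not enough, because we will overlay many runs of Algorithm~I. We need a quantity that adds up over the runs. We use Mader's theorem~\cite{Mader}: if a vertex $v$ has positive degree other than $3$ and meets no bridge, then some two edges $uv,vu'$ can be replaced by $uu'$ without changing the edge-connectivity between any two vertices other than $v$.

Double every edge of $H$. All degrees are now even, so there are no bridges, and this stays true under such replacements. Use them to remove every vertex outside $T+r$, discarding loops. The result is a multigraph $\Gamma$ on $T+r$ with two properties:
\begin{itemize}
\item every nonempty subset of $T$ is left by at least $2k$ edges of $\Gamma$;
\item each edge of $\Gamma$ stands for a walk in $H$ between its ends, and together these walks use each edge of $H$ at most twice.
\end{itemize}
The graph $\Gamma$ is used only in the analysis. A run of Algorithm~I \emph{cuts} an edge of $\Gamma$ if its ends get different labels.

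\begin{theorem}\label{thm:single}
Algorithm~I cuts $O(k\ell^3K/(p\delta))$ edges of $\Gamma$ in expectation. If $p\delta>4\ell^2K$, it gives every terminal the label $\bot$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:pay}, a terminal with a label other than $\bot$ forces $K\ge\eta\delta=p\delta/(4\ell^2)$. This proves the second statement.

For the first, consider an edge $tt'$ of $\Gamma$ with walk $Q$. Let $x$ be the first center whose ball contains $t$ or $t'$. If the edge is cut, then $x$ exists and its ball contains exactly one end. That end is a terminal with label $x$, and some edge of $Q$ crosses level $\rho_x$ of $h_x$.

Suppose this edge of $Q$ is steep. By Lemma~\ref{lem:steep}, at most $k$ steep edges cross that level, and each is used by at most two walks. So this case accounts for at most $2kN$ edges of $\Gamma$.

It remains to bound the probability that a non-steep edge of $Q$ crosses level $\rho_x$. In the free experiment, condition on the order and on the identity of $x$. The only information about $\rho_x$ is that it is at least $\min\{h_x(t),h_x(t')\}$. The exponential distribution is memoryless, so the conditional density of $\rho_x$ is at most $1/\eta$. The levels crossed by non-steep edges of $Q$ have measure at most $c(Q)$, so the probability is at most $c(Q)/\eta$.

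The walks have total cost at most $2K$. After conditioning on acceptance, the expected number of cut edges is thus at most $2k\,\E[N]+4K/\eta$. By Lemma~\ref{lem:count} and $\delta\le k$, this is $O(k\ell K/(\eta\delta))=O(k\ell^3K/(p\delta))$.
\end{proof}

\section{The Tree Embedding}\label{sec:tree}

Theorem~\ref{thm:single} holds for any centers and any sets $A_x$ that meet the input conditions. We now choose them so that vertices with equal labels can share a few hubs. We then combine all scales into a tree, and derive the applications.

\subsection{Choosing Centers and Hubs}\label{sec:hubs}

Fix $p$ and $\delta$, and let $\eta=p/(4\ell^2)$ as before. For $a=0,\dots,\ell$, let $R_a=(\ell-a)\ell\eta$. Thus $R_a\le p/4$ and $R_a=R_{a+1}+\ell\eta$.

\medskip
{\bf Algorithm II.} We define centers of \emph{rank} $a$, each with a set $A^a_x$. A vertex may be a center of several ranks.
\begin{quote}
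(a) A vertex $x\neq r$ is a center of rank $0$ if $f_p(x,\{r\})\le k-\delta$. Its set is $A^0_x=\{r\}$.

(b) For $a=0,\dots,\ell-1$, a vertex $z$ is a center of rank $a+1$ if there are a center $x$ of rank $a$ and a vertex $b$ such that $A=A^a_x+b$ satisfies
\[
z\notin A,\qquad f_p(z,A)\le k-\delta,\qquad \big|\{u: h^p_{z,A}(u)\le R_{a+1}\}\big|\le n/2^{a+1}.
\]
Choose one such $A$ as $A^{a+1}_z$.

(c) For each $a=0,\dots,\ell-1$, run Algorithm~I on the centers of rank $a$.
\end{quote}
Steps (a) and (b) are deterministic and take polynomial time. Each set $A^a_x$ consists of $r$ and at most $a$ other vertices. The cone of a center of rank $a$ is at most $R_a$ on at most $n/2^a$ vertices, and the center itself is one of them. Since $n/2^\ell<1$, there are no centers of rank $\ell$.

Call a set $Z\sse V-r$ \emph{independent} if $f_{2p}(z,Z-z+r)\le k-\delta$ for every $z\in Z$. In words, no member of $Z$ has a large cheap flow to the other members and the root.

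\begin{lemma}\label{lem:indep}
If the vertices of an independent set $Z$ get equal labels in each of the $\ell$ runs in step~(c), then $|Z|\le\ell^2$.
\end{lemma}
\begin{proof}
For $z\in Z$, let $g_z=h^{2p}_{z,Z-z+r}$. By Lemma~\ref{lem:inherit}(i), $f_p(z,\{r\})\le k-\delta$, so $z$ is a center of rank $0$. Let $Z_a$ consist of the vertices of $Z$ whose highest rank is $a$. We show that $|Z_a|\le a+1$. Summing over $a<\ell$ then proves the lemma.

Suppose $|Z_a|\ge a+2$. Each vertex of $Z_a$ lies in its own ball in the run for rank $a$. So their common label in this run is a center $x$, and not $\bot$. Let $A=A^a_x$ and $h=h^p_{x,A}$. Then $h\le\ell\eta$ on $Z_a$.

For distinct $z,z'\in Z$ we have $g_z(z')=g_{z'}(z)=2p$, so $g_z+g_{z'}\ge2p$ by Lemma~\ref{lem:uncross}(ii). Hence each vertex $u$ has $g_z(u)<p$ for at most one $z\in Z$, and the root has this for none. Since $|A-r|\le a$, there are two vertices $z,z'\in Z_a$ such that $g_z\ge p$ and $g_{z'}\ge p$ on all of $A$. In particular $z,z'\notin A$. By Lemma~\ref{lem:inherit}(i),
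\[
f_p(z,A+z')\le k-\delta\qquad\text{and}\qquad f_p(z',A+z)\le k-\delta .
\]

Let $g=h^p_{z,A+z'}$ and $g'=h^p_{z',A+z}$. Lemma~\ref{lem:uncross}(ii) gives $g+g'\ge p$, so the sets $\{g\le R_{a+1}\}$ and $\{g'\le R_{a+1}\}$ are disjoint. Lemma~\ref{lem:uncross}(i) gives $h\le\ell\eta+g$ and $h\le\ell\eta+g'$. So both sets lie in $\{h\le R_a\}$, which has at most $n/2^a$ vertices. One of the two therefore has at most $n/2^{a+1}$ vertices. Then $z$ or $z'$ is a center of rank $a+1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hubs}
Suppose the vertices of $U\sse V-r$ get equal labels in each run in step~(c). In expected polynomial time we can find $Y\sse U$ with $|Y|=O(\ell^3)$ such that
\[
f_{2p}(v,Y+r)>k-\delta\qquad\text{for all } v\in U\setminus Y .
\]
\end{lemma}
\begin{proof}
Start with $Y=\emptyset$, and let $U'$ be the set of vertices of $U\setminus Y$ that violate the inequality. By Lemma~\ref{lem:inherit}(i), enlarging $Y$ can only shrink $U'$. If $|U'|\le2\ell^2$, add $U'$ to $Y$ and stop.

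Otherwise draw a uniformly random $Y'\sse U'$ of size $2\ell^2$. Let $v$ be uniform in $U'\setminus Y'$, and put $Z=Y'+v$. Given $Z$, the vertex $v$ is uniform in $Z$. The vertices $z\in Z$ with $f_{2p}(z,Z-z+r)\le k-\delta$ form an independent set, by Lemma~\ref{lem:inherit}(i). By Lemma~\ref{lem:indep} there are at most $\ell^2$ of them. So $f_{2p}(v,Y'+r)\le k-\delta$ with probability less than $1/2$.

Adding $Y'$ to $Y$ would therefore at least halve $|U'|$ in expectation. By Markov's inequality, it shrinks $U'$ to at most $3/4$ of its size with probability at least $1/3$. Redraw until this happens, and then add $Y'$ to $Y$. The process stops after $O(\ell)$ additions.
\end{proof}

\subsection{Building the Tree}\label{sec:build}

Assume that some cost is positive, since otherwise there is nothing to prove. Let $D_i=c(E)/2^i$, and let $I$ be the first index such that $2\lambda D_I$ is less than every positive edge cost. Then $I$ is polynomial in the input size. Let $\Delta=\{1,2,4,\dots,2^{\lambda-1}\}$.

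\medskip
{\bf Algorithm III.}
\begin{quote}
(a) For each \emph{scale} $i=1,\dots,I$ and each $\delta\in\Delta$, run Algorithm~II with price $p=D_i/\delta$.

(b) For $0\le i\le I$, the nodes at depth $i$ are the classes of vertices of $W$ that have equal labels in every run at scales $1,\dots,i$. The parent of a node is the class at the previous depth that contains it. A node is \emph{blank} if all these labels are $\bot$. In particular, the top node $W$ is blank.

(c) A blank node $U$ has the hub set $Y(U)=\emptyset$. For any other node $U$ at depth $i$, let $Y(U)$ be the union over $\delta\in\Delta$ of the sets given by Lemma~\ref{lem:hubs} with $p=D_i/\delta$. Attach each $v\in W$ as a leaf below its class at depth $I$, with hub set $\{v\}$.

(d) The top node carries no edges. Any other node $U$, with parent $U'$, carries the union over $y\in Y(U)\setminus Y(U')$ of a cheapest set of $k$ edge-disjoint paths from $y$ to $Y(U')+r$.
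\end{quote}

\begin{lemma}\label{lem:cheap}
If $U$ is a node at depth $i\le I$ and $v\in U\setminus Y(U)$, then $\kappa_k(v,Y(U)+r)\le2\lambda D_i$.
\end{lemma}
\begin{proof}
For $i=0$ this holds because $v\in W$ and $D_0=c(E)$. Let $i\ge1$ and $A=Y(U)+r$. We claim that
\begin{equation}\label{eq:served}
f_{2D_i/\delta}(v,A)>k-\delta\qquad\text{for all }\delta\in\Delta .
\end{equation}
If $U$ is not blank, this follows from Lemmas~\ref{lem:hubs} and~\ref{lem:inherit}(i). If $U$ is blank, then $v$ is not a center of rank $0$ at scale $i$, since a center lies in its own ball. So $f_{D_i/\delta}(v,\{r\})>k-\delta$, and~\eqref{eq:served} follows because $f_p$ is nondecreasing in $p$.

Let $\mu_j=\kappa_j(v,A)-\kappa_{j-1}(v,A)$. By~\eqref{eq:served}, $\mu_{k-\delta+1}<2D_i/\delta$. By convexity, the same bound holds for $\mu_{k-j+1}$ whenever $\delta\le j<2\delta$ and $j\le k$. These terms sum to at most $2D_i$ for each $\delta\in\Delta$, and together they make up $\kappa_k(v,A)$.
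\end{proof}

\begin{lemma}\label{lem:feasible}
Algorithm~III produces a tree embedding. A node $U$ at depth $1\le i\le I$ has $c(E_U)\le4\lambda D_i\,|Y(U)|$, and every leaf carries edges of cost zero.
\end{lemma}
\begin{proof}
The hubs of a node belong to its parent. The cost bounds therefore follow from Lemma~\ref{lem:cheap} applied to the parent, and from the choice of $I$.

We show by induction on depth that every hub $y$ of a node $U$ is $k$-connected in the union of the sets carried by $U$ and its ancestors. Let $U'$ be the parent of $U$, and let $S$ contain $y$ but not $r$. If $S$ contains a hub of $U'$, then $k$ edges of the union leave $S$ by induction. Otherwise $S$ separates $y$ from $Y(U')+r$, and each of the $k$ paths of $y$ in step~(d) leaves $S$. Every $v\in W$ is the hub of its own leaf, so the lemma follows.
\end{proof}

Fix $T\sse W$, and let $K$ and $\Gamma$ be as in Section~\ref{sec:single}.

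\begin{lemma}\label{lem:nodes}
For $1\le i\le I$, the expected number of non-blank nodes at depth $i$ that meet $T$ is $O(\ell^4\lambda K/D_i)$. If $D_i>4\ell^2K$, there are none.
\end{lemma}
\begin{proof}
Every run at scale $j$ has $p\delta=D_j$. The second statement thus follows from Theorem~\ref{thm:single}.

Let $U$ be a non-blank node at depth $i$ that meets $T$. At least $2k$ edges of $\Gamma$ leave $U\cap T$. Each leads either to a terminal in another class or to the root, whose labels are all $\bot$. So each is cut by some run at a scale $j\le i$. An edge of $\Gamma$ is counted in this way for at most two nodes. Hence the number of such nodes is at most $1/k$ times the total number of edges cut by these runs. There are $\ell\lambda$ runs at each scale, so by Theorem~\ref{thm:single} the expectation is at most
\[
\frac1k\sum_{j\le i}\ell\lambda\cdot O\Big(\frac{k\ell^3K}{D_j}\Big)=O\Big(\frac{\ell^4\lambda K}{D_i}\Big).\qedhere
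\]
\end{proof}

Let $C_i$ be the sum of $c(E_U)$ over the nodes $U$ at depth $i$ that meet $T$, so that $w(T)=\sum_{i=1}^I C_i$. Blank nodes carry no edges. We bound $C_i$ in three ranges.
\begin{itemize}
\item If $D_i>4\ell^2K$, then $C_i=0$ by Lemma~\ref{lem:nodes}. This covers all scales when $K=0$.
\item Suppose $D_i\le K/n$. The hub sets at one depth are disjoint, so $C_i\le4\lambda nD_i$ by Lemma~\ref{lem:feasible}. These scales contribute at most $8\lambda K$ in total.
\item There are $O(\ell)$ other scales. Each node has $O(\ell^3\lambda)$ hubs, so Lemmas~\ref{lem:feasible} and~\ref{lem:nodes} give
\[
\E[C_i]\ \le\ O(\ell^4\lambda K/D_i)\cdot O(\ell^3\lambda)\cdot4\lambda D_i\ =\ O(\ell^7\lambda^3K).
\]
\end{itemize}
Adding these bounds gives our main result.

\begin{theorem}\label{thm:main}
For every $G$, $r$ and $k$, Algorithm~III runs in expected polynomial time and outputs a tree embedding such that $\E[w(T)]\le\alpha\cdot\opt(T)$ for every $T\sse W$, where $\alpha=O(\log^8n\,\log^3(2k))$.
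\end{theorem}

Merging every node that has a single child with that child leaves at most $2n$ nodes and does not increase $w$. Note also that $T\mapsto\E[w(T)]$ is a weighted coverage function. So $\opt$ is within a factor $\alpha$ of a monotone submodular function, for every $k$.

\subsection{Online and Offline Algorithms}\label{sec:apps}

Online ratios below are against an oblivious adversary, with the graph known in advance. The simplest use of the embedding is to buy $P_t$ when terminal $t$ arrives. This is $\alpha$-competitive for~\eqref{eq:ip}, and the purchase for $t$ does not depend on the other terminals. Taking the first terminal as the root gives the same ratio when all terminals must be pairwise $k$-edge-connected.

\medskip
{\bf Groups.} We are given groups $S_1,\dots,S_m\sse V-r$, and seek a cheapest edge set in which each group has a $k$-connected vertex. We use two results on the group Steiner problem in trees with $O(n)$ nodes. Garg, Konjevod and Ravi~\cite{GKR00} give a randomized $O(\log n\log(2m))$-approximation algorithm. Alon et al.~\cite{AAABN} give a randomized online algorithm whose ratio is polylogarithmic in $n$ and $m$. Both run in polynomial time.

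\begin{theorem}\label{thm:group}
For every $k$, the group problem has a randomized polynomial-time $O(\alpha\log n\log(2m))$-approximation algorithm. If the groups arrive online, it has a randomized polynomial-time algorithm with competitive ratio polylogarithmic in $n$, $k$ and $m$. If the groups have their own requirements, all at most $k$ and with $\nu$ distinct values, both ratios grow by a factor $\nu$.
\end{theorem}
\begin{proof}
Sample the tree, and give the edge above each node $U$ the weight $c(E_U)$. Solve the group Steiner problem on this tree with the groups $S_j\cap W$, offline or online. Whenever the edge above $U$ is bought, buy $E_U$. Every leaf that is reached becomes $k$-connected, and we pay at most the weight of the tree solution.

An optimal solution in $G$ makes some set $T^*$ of representatives $k$-connected, and its cost is $\opt(T^*)$. The set $T^*$ does not depend on our random choices. The subtree it spans is feasible for the tree instance, and its expected weight is at most $\alpha\cdot\opt(T^*)$.

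For different requirements, use a separate tree for each value. The optimum for the groups with one value is at most the overall optimum.
\end{proof}

{\bf Concave costs.} Each $t\in W$ has a demand $d_t\ge0$ and must be assigned $k$ edge-disjoint paths to $r$. The \emph{load} $L_e$ of an edge is the total demand of the vertices whose paths use it. The cost is $\sum_e c_eF(L_e)$, where $F$ is concave and nondecreasing with $F(0)=0$. The proof below combines the decomposition of concave functions used by Goel and Estrin~\cite{GE} with sampling as in~\cite{GKRough}.

\begin{theorem}\label{thm:bulk}
Assign to each $t\in W$ any $k$ edge-disjoint $t$--$r$ paths inside $P_t$. For every demand vector $d$ and every $F$ as above, the expected cost is at most $\frac{e}{e-1}\,\alpha$ times the optimum for $d$ and $F$.
\end{theorem}
\begin{proof}
Let $d(U)$ be the total demand of the leaves in the subtree of $U$. Since $F$ is monotone and subadditive, our cost is at most $\sum_U c(E_U)F(d(U))$. Let $L^*_e$ be the loads of an optimal solution.

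Only the values of $F$ at subset sums of the demands matter. On this finite set, $F$ is a nonnegative combination of functions $z\mapsto\min\{z,M\}$ with $M>0$. So it suffices to show, for each $M>0$, that
\[
\E\Big[\sum_U c(E_U)\min\{d(U),M\}\Big]\ \le\ \frac{e}{e-1}\,\alpha\sum_{e\in E} c_e\min\{L^*_e,M\}.
\]
Put each $t\in W$ into a set $T$ with probability $1-\exp(-d_t/M)$, independently of each other and of the tree. A set of total demand $z$ meets $T$ with probability $1-\exp(-z/M)$. This probability lies between $\frac{e-1}{e}\min\{z/M,1\}$ and $\min\{z/M,1\}$. So the left side is at most
\[
\frac{e}{e-1}\,M\,\E[w(T)]\ \le\ \frac{e}{e-1}\,M\alpha\,\E[\opt(T)].
\]
The paths that the optimal solution assigns to the vertices of $T$ form a feasible solution for $T$. Hence $\E[\opt(T)]\le\sum_{e\in E} c_e\min\{L^*_e/M,1\}$, which completes the proof.
\end{proof}

\appendix

\section{Limitations of Oblivious Solutions}\label{sec:limits}

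A tree embedding gives each request a solution that does not depend on the other requests. Call any random assignment with this property \emph{oblivious}. We show that Theorem~\ref{thm:main} cannot be extended to arbitrary pairs or to mixed requirements.

\begin{lemma}
In each of the following settings, there are instances on which every oblivious assignment has expected cost $\Omega(\sqrt n)$ times the optimum for some set of requests:
\begin{itemize}
\item[(i)] requests are pairs of vertices, all with requirement $2$;
\item[(ii)] requests share a root but have different requirements.
\end{itemize}
\end{lemma}
\begin{proof}
Take vertices $v_0,\dots,v_N$, edges $e_i=v_{i-1}v_i$ of cost $1$, and an edge $e^*=v_0v_N$ of cost $\sqrt N$. For (i), add one free edge parallel to each $e_i$, and let request $i$ be the pair $(v_{i-1},v_i)$. For (ii), add $N-i+1$ free edges parallel to $e_i$, and let request $i$ ask for $N-i+2$ paths from $v_i$ to the root $v_0$.

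In both cases, the free edges fall one short of request $i$ on the cut $\{v_i,\dots,v_N\}$. Every other cut separating that request contains enough free edges. So, given the free edges, request $i$ is satisfied exactly when $e_i$ or $e^*$ is bought.

Suppose some request is assigned $e^*$ with probability at least $1/2$. On this request alone, the expected cost is at least $\sqrt N/2$ and the optimum is at most $1$. Otherwise each request $i$ is assigned $e_i$ with probability more than $1/2$. On all $N$ requests, the expected cost is then at least $N/2$ and the optimum is at most $\sqrt N$.
\end{proof}

A polylogarithmic online algorithm for arbitrary pairs, if one exists, must therefore adapt its purchases to earlier requests.

\end{document}
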